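\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{repmain}{Theorem \ref{thm:main}}
\newtheorem*{repdemands}{Theorem \ref{thm:demands}}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Grow}{\textup{\textsc{Grow}}}
\newcommand{\Release}{\textup{\textsc{Release}}}

\title{Max-Min Submodular Allocation:\\ A Constant Factor for Santa Claus in Quasi-Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
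\maketitle

\begin{abstract}
Many allocation problems ask to divide $n$ items among $k$ agents with monotone submodular utilities $f_1,\ldots,f_k$, so that the allocated items form a member of a given family $\F$. When $\F$ is a matroid, the total utility and its multivariate generalization can both be maximized within a constant factor. We study the egalitarian objective: $\max\,\min_i f_i(S_i): S_1\uplus\cdots\uplus S_k\in\F$. For additive utilities and $\F=2^V$ this is the Santa Claus problem. It is NP-hard to approximate within any factor below $2$, while earlier algorithms achieve a polylogarithmic factor in quasi-polynomial time.

We give a deterministic \emph{constant} factor approximation that runs in time $n^{O(\log n)}$. It applies to arbitrary monotone submodular utilities given by value oracles, and to an arbitrary matroid $\F$. More generally, for every $\alpha$ above an absolute constant we obtain an $\alpha$-approximation in time $n^{O(1+\log n/\log\alpha)}$. Consequently the Santa Claus problem has no super-constant NP-hardness of approximation unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$.
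\end{abstract}

\section{Introduction}
\label{sec:intro}

Submodular functions are the standard model for utilities with diminishing returns. Much of their algorithmic theory has grown out of the question of how to divide indivisible items among several agents, which arises in combinatorial auctions, scheduling, sensor placement and fair division.

Let $V$ be a set of $n$ items. A function $f:2^V\to\R_+$ is \emph{submodular} when $f(S\cup T)+f(S\cap T)\le f(S)+f(T)$ for all $S,T\subseteq V$, and \emph{monotone} when adding items never lowers its value. All our utilities are monotone and submodular, vanish on $\emptyset$, and are accessed through value oracles. Matroids are accessed through independence oracles. An \emph{$\alpha$-approximation}, where $\alpha\ge1$, returns a solution of value at least $\OPT/\alpha$.

Santiago and Shepherd \cite{SS16} proposed the following multivariate model for allocation problems:
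\begin{equation}
\label{eq:MV}
\mbox{MVSO($\F$)}\qquad \max\ f(S_1,\ldots,S_k):\ S_1\uplus\cdots\uplus S_k\in\F .
\end{equation}
Here $\uplus$ denotes disjoint union, and $f$ is submodular as a function of the set of chosen agent--item pairs. They asked how much approximability is lost in passing from one agent to $k$ agents, and showed that for matroids nothing is lost. In particular the total utility $\sum_i f_i(S_i)$ can be maximized within a factor $e/(e-1)$. An allocation of large total utility may still leave some agents with nothing. We therefore ask the same question for \emph{max-min submodular allocation}:
\begin{equation}
\label{eq:MM}
\mbox{MMSA($\F$)}\qquad \max\ \min_{i\in[k]} f_i(S_i):\ S_1\uplus\cdots\uplus S_k\in\F .
\end{equation}
We assume $k\le n$, since otherwise the optimum is zero, and also $n\ge2$.

\subsection{Max-min submodular allocation}

The objective in \eqref{eq:MM} is not submodular on agent--item pairs. With two agents, serving either one alone is worth nothing, while serving both has positive value. The reductions of \cite{SS16} therefore do not apply. The following two cases motivate the problem.

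\begin{example}[Santa Claus]
Let $\F=2^V$ and $f_i(S)=\sum_{v\in S}p_{iv}$ for arbitrary numbers $p_{iv}\ge0$. This is the Santa Claus problem, also called max-min fair allocation \cite{BD05,BS06}. Whether it admits a constant factor approximation is a long-standing question in scheduling and fair division; see \cite{BR23,BLMRS24}.
\end{example}

\begin{example}[Service guarantees]
\label{ex:demands}
The capacitated model of \cite{SS16} adds a constraint $S_i\in\F_i$ for each agent. Suppose that sensors are to be distributed among $k$ locations under a global budget, and that location $i$ must reach coverage $b_i$. Then $\F$ is a uniform matroid and $\F_i=\{S:f_i(S)\ge b_i\}$. Deciding feasibility is the decision version of MMSA($\F$) for the utilities $f_i/b_i$.
\end{example}

\subsection{Our contributions}

Our main result is that, for matroids and in quasi-polynomial time, the max-min objective loses only a constant factor.

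\begin{theorem}
\label{thm:main}
There is an absolute constant $C$ and a deterministic $C$-approximation for MMSA($\F$), for every matroid $\F$, that runs in time $n^{O(\log n)}$.
\end{theorem}

As far as we know, the best earlier factor in quasi-polynomial time was polylogarithmic, even for additive utilities and $\F=2^V$ \cite{CCK09,BMR25}. Our proof gives $C=2\cdot9^{13}$, which we have not tried to optimize. Running times count oracle calls and arithmetic operations.

Theorem~\ref{thm:main} is the case $\rho=9$ of a trade-off, which we state in the setting of Example~\ref{ex:demands}.

\begin{theorem}
\label{thm:demands}
Let $\F$ be a matroid, let $b_1,\ldots,b_k>0$, and let $\rho\ge9$ be an integer. In deterministic time $n^{O(1+\log n/\log\rho)}$ one can either find sets with $S_1\uplus\cdots\uplus S_k\in\F$ and $f_i(S_i)\ge\rho^{-13}b_i$ for all $i$, or correctly report that no feasible allocation has $f_i(S_i)\ge b_i$ for all $i$.
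\end{theorem}

We do not obtain a constant factor in polynomial time. Theorem~\ref{thm:main} does, however, limit what NP-hardness reductions can show.

\begin{corollary}
Unless $\mathrm{NP}\subseteq\mathrm{DTIME}(n^{O(\log n)})$, it is not NP-hard to approximate the Santa Claus problem within the constant $C$.
\end{corollary}

The proof uses no relaxation of the problem. It rests on a counting fact: in a matroid, occupying one more element destroys at most one element of an optimal solution. This helps only if the two elements are equally important, and in general they are not. An item may be all that one agent needs and a negligible part of what another needs.

We remove this difficulty by lifting the instance to many copies of the matroid, indexed by two integers. Elements compete only within a copy, and all elements of a copy have the same weight. We solve the lifted instance by a local search that calls a recursive greedy algorithm. We then merge the copies, one index at a time, by two runs of an ascending auction.

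Each of these four stages starts from bundles that weigh much more than their owners, so that they are hard to destroy. It produces smaller bundles that weigh much less than their owners, so that they destroy little. Each stage thus needs its own weight function, and the two indices supply a whole family of them. Table~\ref{tab:stages} lists the parameters.

\subsection{Related work}

{\bf Additive Utilities.}
Bez\'akov\'a and Dani \cite{BD05} proved that factors below $2$ are NP-hard. Bansal and Sviridenko \cite{BS06} showed that the configuration LP has integrality gap $\Omega(\sqrt k)$. Chakrabarty, Chuzhoy and Khanna \cite{CCK09} gave an $\tilde O(n^{\epsilon})$-approximation in time $n^{O(1/\epsilon)}$ for $\epsilon=\Omega(\log\log n/\log n)$, which yields a polylogarithmic factor in quasi-polynomial time. Theorem~\ref{thm:demands} continues this trade-off down to a constant. Bateni, Charikar and Guruswami \cite{BCG09} isolated a special case about arborescences of large out-degree. For that case, on layered graphs, Bamas and Rohwedder \cite{BR23} reached a factor $\mathrm{poly}(\log\log n)$ in quasi-polynomial time. Constant factors are known for the restricted case $p_{iv}\in\{0,p_v\}$ \cite{Feige08,AFS12,PS16,AKS17,DRZ20}.

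\medskip\noindent
{\bf Submodular Utilities.}
The sum of the utilities can be approximated within $e/(e-1)$ \cite{CCPV11,SS16,SS18}, and for $\F=2^V$ their geometric mean can be approximated within a constant \cite{LV21}. For their minimum, again with $\F=2^V$, Goemans et al.\ \cite{GHIM09} gave a polynomial factor. Bamas, Garg and Rohwedder \cite{BGR21} gave $O(\log\log n)$ in the restricted case. Bamas, Morell and Rohwedder \cite{BMR25} extended the guarantees of \cite{CCK09} to general monotone submodular utilities.

\medskip\noindent
{\bf Techniques.}
Several of our ingredients have earlier sources. Encoding the assignment of big items by a matroid follows \cite{DRZ20,BLMRS24}. Layered copies of an instance appear in \cite{CCK09,BCG09}, and copies of the ground set are also the basis of the lifting in \cite{SS16}. Recursive greedy algorithms come from network design \cite{Charikar99,CP05}. Our local search descends from Haxell's alternating trees \cite{Haxell95,AFS12}, with a logarithmic bound on the depth as in \cite{PS16}. Bamas and Rohwedder \cite{BR23} already used such a search to pass from one arborescence to many. The auction is a form of deferred acceptance with rising prices \cite{KC82}, run on a matroid as in \cite{Fleiner01}. The parts we believe to be new are the lifting by two indices, the auction that undoes it, and the weighted analyses that keep the loss of each stage independent of the number of layers.

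\section{Reduction to a layered problem}
\label{sec:reduction}

Fix $\rho\ge9$ and let $h=\lceil\log_\rho n\rceil\ge1$. We divide each $f_i$ by $b_i$, and call the instance \emph{feasible} if there are sets with $S_1^*\uplus\cdots\uplus S_k^*\in\F$ and $f_i(S_i^*)\ge1$ for all $i$. In this section we restate the problem in terms of a single matroid, define the lifted instance, and describe the auction that merges its copies.

\subsection{Tokens and weights}

We often need several occurrences of one matroid element. We therefore work with \emph{tokens}: distinct objects, each carrying an element. A set of tokens is independent if their elements are distinct and form an independent set. This is again a matroid, in which tokens carrying the same element are parallel.

A set $K$ is \emph{independent over} a set $Z$ if $r(Z\cup K)=r(Z)+|K|$, where $r$ is the rank function. It is then independent over every subset of $Z$. A weight function on a direct sum of matroids is \emph{uniform} if it is positive and constant on each summand. We use two standard facts, proved in Appendix~\ref{sec:matroids}.

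\begin{lemma}
\label{lem:count}
Let $\omega$ be a uniform weight function.
\begin{enumerate}
\item[(a)] If $K$ is independent over $Z$ and spanned by $Z\cup P$, then $\omega(K)\le\omega(P)$.
\item[(b)] If $K$ is independent over $Z$, then for every $P$ some $K'\subseteq K$ is independent over $Z\cup P$ and satisfies $\omega(K\setminus K')\le\omega(P)$.
\item[(c)] Let $Z$ be linearly ordered and let $J$ be independent. The tokens of $Z$ that are spanned by their predecessors have total weight at most $\omega(Z\setminus J)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Multiple exchange \cite{Woodall74,GM75}]
\label{lem:exchange}
Let $Z,T,K_1,\ldots,K_q$ be disjoint. Suppose that $Z\cup T$ and $Z\cup K_1\cup\cdots\cup K_q$ are independent. Then there are disjoint sets $T_1,\ldots,T_q\subseteq T$ such that $Z\cup(T\setminus T_j)\cup K_j$ is independent for every $j$.
\end{lemma}

\subsection{Tickets and bundles}

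An item $v$ is \emph{big} for agent $i$ if $f_i(\{v\})\ge\rho^{-13}$. For each agent we introduce a new element $a_i$, its \emph{ticket}, which stands for the right to one big item. Define $\M$ on $V\cup\{a_1,\ldots,a_k\}$ as follows. An item is represented by itself, and $a_i$ may be represented by any item that is big for $i$. A set is independent if it has distinct representatives that form a member of $\F$. This is the matroid induced from $\F$ through a bipartite graph, and independence in it can be tested in polynomial time by matroid intersection \cite{Schrijver03}.

A \emph{bundle} for agent $i$ is a finite set $B$ of tokens. Each $e\in B$ carries an item and a \emph{tag} $t(e)=\rho^{-s}$ with $s\in\{13,\ldots,13+h\}$. We require
\begin{equation}
\label{eq:bundle}
t_B(S)\le f_i(S)\qquad\mbox{for all }S\subseteq V,
\end{equation}
where $t_B(S)$ is the sum of the tags of those tokens of $B$ whose items lie in $S$. The \emph{size} of $B$ is $t(B)=\sum_{e\in B}t(e)$. Subsets of bundles are bundles, and \eqref{eq:bundle} can be tested in strongly polynomial time by submodular minimization \cite{Schrijver03}.

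A \emph{$\theta$-solution} gives every agent either its ticket or a bundle of size at least $\theta$, so that all these tokens are distinct and together independent. A $\rho^{-13}$-solution yields the allocation required in Theorem~\ref{thm:demands}: we give each agent the representatives of its tokens.

\begin{lemma}
\label{lem:opt}
If the instance is feasible, there are a set $L\subseteq[k]$ and bundles $O_i$ for $i\in L$ with the following properties.
\begin{enumerate}
\item[(a)] Giving $O_i$ to each $i\in L$, and tickets to the other agents, is a $\rho^{-2}$-solution.
\item[(b)] Let $i\in L$ and let $B$ be a bundle for $i$ disjoint from $O_i$. The tokens $e\in O_i$ for which $B+e$ is not a bundle have total tag at most $t(B)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $L$ consist of the agents $i$ for which $S_i^*$ contains no big item. For $i\in L$, order $S_i^*$ and let $y(v)$ be the marginal value of $v$ with respect to its predecessors. Then $y(v)<\rho^{-13}$, $y(S_i^*)\ge1$, and $y(S)\le f_i(S)$ for all $S\subseteq S_i^*$. The items with $y(v)\ge1/(2n)$ have total $y$-value at least $1/2$. For each of them put a token in $O_i$, tagged with the largest power of $\rho$ that is at most $y(v)/2$. This tag exceeds $y(v)/(2\rho)\ge\rho^{-h-2}$, so it lies in the allowed range. Moreover $t(O_i)\ge1/(4\rho)\ge\rho^{-2}$. The allocation $(S_1^*,\ldots,S_k^*)$ supplies the representatives, which proves (a).

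For (b), let $U$ be the set of tokens in question. The function $g=f_i-t_B$ is nonnegative and submodular, and hence subadditive. For each $e\in U$ there is a set $S_e$ that contains the item of $e$ and has $g(S_e)<t(e)$. The union $S$ of these sets satisfies $f_i(S)\ge2t(U)$ by the choice of the tags. Hence $2t(U)-t(B)\le g(S)\le t(U)$.
\end{proof}

\subsection{The lifting reduction}
\label{sec:lift}

The lifted matroid $\bar\M$ is the direct sum of copies of $\M$, one for each pair of integers $(\ell,d)$ with $-h-2\le\ell\le h$ and $-1\le d\le h$. The copies with second index $d$ form \emph{layer} $d$. We write $m$ for the rank of $\bar\M$; it is polynomial in $n$.

There is a lifted agent $x=(i,\ell,d)$ for every $i\in[k]$ and all $\ell,d\in\{0,\ldots,h\}$. We say that $x$ lies in layer $d$. Its options are as follows.
\begin{itemize}
\item Its ticket $a_x$ is the element $a_i$ in copy $(\ell,d)$.
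\item Its bundles are the bundles of $i$, where a token with tag $\rho^{-s}$ is placed in copy $(\ell+11-s,\,d-1)$.
\end{itemize}
We define $\theta$-solutions as before. For a set $X$ of agents, $a(X)$ denotes the set of their tickets.

For an integer $p$, let $\omega_p$ be the uniform weight function with value $\rho^{\ell+(11-p)d}$ on copy $(\ell,d)$. The weight of an agent is the weight of its ticket. The placement rule gives
\begin{equation}
\label{eq:weights}
\omega_p(e)=\rho^{p}\,t(e)\,\omega_p(x)\qquad\mbox{for every token $e$ in a bundle for $x$.}
\end{equation}

Suppose that the instance is feasible. Let $\bar L$ be the set of lifted agents $(i,\ell,d)$ with $i\in L$, and give each $x=(i,\ell,d)\in\bar L$ its own duplicate $O_x$ of $O_i$. For $N\subseteq\bar L$ write $O(N)=\bigcup_{x\in N}O_x$. These tokens appear only in the analysis, and are distinct from all tokens created by our algorithms.

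\begin{claim}
\label{claim:lift}
The set $O(\bar L)$ together with the tickets of the lifted agents outside $\bar L$ is independent in $\bar\M$.
\end{claim}
\begin{proof}
A token of $O_i$ with tag $\rho^{-s}$ can be placed in copy $(\ell,d)$ only by the agent $(i,\ell-11+s,d+1)$. So each copy receives a duplicate of a subset of the solution in Lemma~\ref{lem:opt}(a).
\end{proof}

In Section~\ref{sec:layered} we prove the following.

\begin{proposition}
\label{prop:layered}
In time $n^{O(h)}$ one can either find a $\rho^{-7}$-solution of the lifted instance, or correctly report that the original instance is infeasible.
\end{proposition}

\begin{table}[ht]
\centering
\caption{Weights and bundle sizes in the four stages}
\label{tab:stages}
\medskip
\begin{tabular}{|l|c|c|c|c|}
\hline
\textbf{Stage} & \textbf{Weight} & \textbf{Size before} & \textbf{Size after} & \textbf{Section}\\
\hline
Recursive greedy & $\omega_3$ & $\rho^{-2}$ & $\rho^{-4}$ & \ref{sec:greedy}\\
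Local search & $\omega_5$ & $\rho^{-4}$ & $\rho^{-7}$ & \ref{sec:local}\\
Auction removing $d$ & $\omega_8$ & $\rho^{-7}$ & $\rho^{-10}$ & \ref{sec:auction}, \ref{sec:final}\\
Auction removing $\ell$ & $\omega_{11}$ & $\rho^{-10}$ & $\rho^{-13}$ & \ref{sec:auction}, \ref{sec:final}\\
\hline
\end{tabular}
\end{table}

\subsection{Merging copies by an auction}
\label{sec:auction}

A lifted solution may use an item once in every copy. We now show how to merge a sequence of copies with a loss that does not depend on their number. Since we do this twice, we use a general setting.

Let $\N$ be a direct sum of matroids with a uniform weight function $\kappa$. Let $\A$ be a finite set of agents with tickets in $\N$, and let $p\le11$ and $H$ be positive integers. For each $x\in\A$ and each \emph{level} $u\in\{0,\ldots,H\}$ we are given an \emph{offer}. It is either the ticket $a_x$, or a set $B_{x,u}$ of tokens with tags at most $\rho^{-13}$ and size at least $\rho^{1-p}$. The sets $B_{x,u}$ are disjoint, and each of their tokens $e$ has its own integer level $u(e)\le H$, which may be negative. We assume the following.
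\begin{enumerate}
\item[(A1)] For every integer $u$, the tickets offered at level $u$ and the tagged tokens with $u(e)=u$ together form an independent set $J_u$.
\item[(A2)] For every $e\in B_{x,u}$ we have $\kappa(e)\rho^{u(e)}=\rho^p\,t(e)\,\kappa(a_x)\rho^{u}$.
\item[(A3)] For every $x\in\A$ we have $\kappa(a_x)\rho^H\ge\kappa(a(\A))$.
\end{enumerate}

\begin{lemma}
\label{lem:auction}
Under these assumptions one can, in polynomial time, choose for every $x\in\A$ either $a_x$ or a subset of some $B_{x,u}$ of size at least $\rho^{-p-2}$, so that the chosen tokens are independent.
\end{lemma}
\begin{proof}
Put $\theta=\rho^{-p-2}$, so that every tag is at most $\theta$. The auction maintains a set of tagged tokens called \emph{bids} and a set of \emph{abandoned} pairs $(x,u)$. Both are initially empty. The level $u_x$ of the ticket $a_x$ is the least $u$ such that $x$ is offered a set $B_{x,u}$ and $(x,u)$ is not abandoned. If there is no such $u$, then $u_x=H+1$.

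List all tickets and all bids by decreasing level. Within a level put bids before tickets, and break the remaining ties by a fixed order. A listed token is \emph{rejected} if it is spanned by its predecessors, and \emph{accepted} otherwise. The accepted tokens are independent. Repeat the following step for as long as possible.
\begin{quote}
Choose $x$ such that $u_x\le H$, the ticket $a_x$ is rejected, and the accepted bids in $B_{x,u_x}$ have size less than $\theta$. If some token of $B_{x,u_x}$ is not yet a bid, make it a bid. Otherwise abandon $(x,u_x)$.
\end{quote}
Each step uses up a token or a pair, so there are polynomially many steps. At the end, every agent with $u_x\le H$ has an accepted ticket or enough accepted bids. It remains to show that no ticket of level $H+1$ is rejected.

Bids are never withdrawn and tickets only move up. So a rejected bid stays rejected, and a rejected ticket stays rejected for as long as its level is unchanged.

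Define the \emph{price} of a token $e$ of level $u$ to be $\kappa(e)\rho^u$, and the price of a pair $(x,u)$ to be $\kappa(a_x)\rho^u$. In the final state let $\Pi_{\rm bid}$, $\Pi_{\rm rej}$, $\Pi_{\rm tic}$ and $\Pi_{\rm ab}$ be the total prices of all bids, of the rejected bids, of the rejected tickets and of the abandoned pairs. We bound
\[
\Phi=\Pi_{\rm rej}+\Pi_{\rm tic}/\rho .
\]

If $(x,u)$ is abandoned, the rejected bids in $B_{x,u}$ have size at least $\rho^{1-p}-\theta\ge4\rho^{-p}$. By (A2),
\begin{equation}
\label{eq:ab}
\Pi_{\rm ab}\le\Pi_{\rm rej}/4\le\Phi/4 .
\end{equation}

Next suppose that $B_{x,u}$ contains a bid. Then either $(x,u)$ is abandoned, or $a_x$ ends at level $u$ and is rejected. The accepted bids in $B_{x,u}$ have size at most $2\theta$, because they had size less than $\theta$ just before the last bid from this set. By (A2) their price is at most $2\rho^{-2}$ times the price of $(x,u)$. Hence
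\begin{equation}
\label{eq:bid}
\Pi_{\rm bid}\le\Pi_{\rm rej}+2\rho^{-2}(\Pi_{\rm ab}+\Pi_{\rm tic})\le2\Phi .
\end{equation}

Finally fix an integer $u\le H$. Let $Z_u$ be the initial segment of the list that consists of all tokens of level above $u$ and the bids of level $u$. By Lemma~\ref{lem:count}(c) and (A1), the rejected bids of level $u$ and the rejected tickets of level $u+1$ have total weight at most $\kappa(Z_u\setminus J_u)$. The set $Z_u\setminus J_u$ consists of bids of level above $u$ and of tickets. If $u\ge0$ and $a_x$ is one of these tickets, then $x$ is offered a set $B_{x,u}$ and $u_x>u$, so $(x,u)$ is abandoned. If $u<0$ we bound the weight of these tickets by $\kappa(a(\A))$. Multiplying by $\rho^u$ and summing over all $u\le H$ gives
\[
\Phi\ \le\ \Pi_{\rm ab}+\frac{\Pi_{\rm bid}+\kappa(a(\A))}{\rho-1}\ \le\ \frac{\Phi}{4}+\frac{\Phi}{4}+\frac{\kappa(a(\A))}{8},
\]
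where we used \eqref{eq:ab}, \eqref{eq:bid} and $\rho\ge9$. Thus $\Phi\le\kappa(a(\A))/4$. A rejected ticket $a_x$ of level $H+1$ would give $\Phi\ge\kappa(a_x)\rho^H$, which contradicts (A3).
\end{proof}

\section{Solving the layered problem}
\label{sec:layered}

In this section we prove Proposition~\ref{prop:layered} and then the main theorems. In Sections~\ref{sec:greedy} and~\ref{sec:local} all agents are lifted agents. A \emph{request} is a pair $(x,B)$, where $B$ is a bundle for $x$ of size at least $\rho^{-4}$.

\subsection{A recursive greedy algorithm}
\label{sec:greedy}

The first routine tries to add a bundle for an agent $x$ to an independent set $Q$. It may push the ticket of another agent out of $Q$, provided that it recursively finds a bundle for that agent. The tickets of a fixed set $X$ of \emph{frozen} agents may not be pushed out.

\medskip\noindent
{\bf Procedure} $\Grow(x,Q)$. Start with $B=\emptyset$. While $t(B)<\rho^{-4}$, try in turn every item and tag for which the corresponding new token $e$ makes $B+e$ a bundle for $x$.
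\begin{itemize}
\item If $Q+e$ is independent, then $e$ succeeds, and we replace $Q$ by $Q+e$.
\item Otherwise try every ticket $a_y$ with $y\notin X$ on the unique circuit of $Q+e$, and call $\Grow(y,Q+e-a_y)$. As soon as one call succeeds, $e$ succeeds, and we replace $Q$ by the set that this call returns.
\end{itemize}
Add the first successful token to $B$ and begin the next round. If no token succeeds, the call fails and its changes are discarded. Once $t(B)\ge\rho^{-4}$, return $Q$, the request $(x,B)$, and the requests returned by the successful recursive calls.

\medskip
A successful call $\Grow(x,Q)$ thus returns requests $(y,B_y)$ for all $y$ in a set $N+x$, such that
\begin{equation}
\label{eq:output}
N\cap X=\emptyset\qquad\mbox{and}\qquad (Q\setminus a(N))\cup\bigcup_{y\in N+x}B_y\ \mbox{ is independent.}
\end{equation}
A call has at most $m+1$ rounds, so it makes polynomially many recursive calls. Each of them is for an agent one layer lower. The running time is therefore $n^{O(h)}$.

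\begin{claim}
\label{claim:thin}
At the start of each round of $\Grow(x,Q)$, and on return, the tokens that have been added to $Q$ have total $\omega_3$-weight at most $\omega_3(x)$.
\end{claim}
\begin{proof}
We use induction on the layer. We always have $t(B)\le2\rho^{-4}$, so $\omega_3(B)\le2\omega_3(x)/\rho$ by \eqref{eq:weights}. If $e\in B$ pushed out $a_y$, the two lie in the same copy, so the call for $y$ added weight at most $\omega_3(y)=\omega_3(e)$. The total is at most $2\omega_3(B)\le\omega_3(x)$.
\end{proof}

For the rest of this subsection assume that the instance is feasible. We track the part of the optimal solution that an agent can still use. A \emph{plan} for $x\in\bar L$ with respect to $Q$ is a pair $(N,K)$ such that $N\subseteq\bar L\setminus X$ consists of agents in layers below that of $x$, and $K\subseteq O(N+x)$ is independent over $Q\setminus a(N)$. The \emph{lost set} of the plan is $O(N+x)\setminus K$. The next lemma splits a joint plan for several agents into separate ones.

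\begin{lemma}
\label{lem:split}
Let $Q$ be independent, and let $R\subseteq\bar L$ and $N\subseteq\bar L\setminus X$ be disjoint. Let $K\subseteq O(R\cup N)$ be independent over $Q\setminus a(N)$. Then the agents of $R$ have plans with respect to $Q$ whose lost sets are disjoint subsets of $O(R\cup N)\setminus K$.
\end{lemma}
\begin{proof}
We choose disjoint sets $N_x\subseteq N$ for $x\in R$, one layer at a time from the top. Suppose that their members in the layers above $d$ have been chosen. This determines the set $K_x^d$ of tokens of $K\cap O(N_x+x)$ in layer $d$, and these sets are disjoint. Let $T$ be the part of $Q\cap a(N)$ in layer $d$, and let $Z$ be the rest of $Q$ in that layer. Apply Lemma~\ref{lem:exchange} to $Z$, $T$ and the nonempty sets $K_x^d$, and add the owners of the resulting tickets $T_x$ to $N_x$. Then $K_x^d$ is independent over the part of $Q\setminus a(N_x)$ in layer $d$.

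The set $K_x^d$ is empty unless $x$ lies above layer $d$, so all of $N_x$ lies below $x$. Since the layers are direct summands, $(N_x,K\cap O(N_x+x))$ is a plan for $x$. The lost sets are disjoint because the sets $N_x+x$ are.
\end{proof}

\begin{lemma}
\label{lem:grow}
Let $Q$ be independent. If $x\in\bar L$ has a plan with respect to $Q$ whose lost set has $\omega_3$-weight at most $2\omega_3(x)$, then $\Grow(x,Q)$ succeeds.
\end{lemma}
\begin{proof}
We use induction on the layer $d$ of $x$. All weights in this proof are $\omega_3$-weights. Let $(N,K)$ be the plan. Consider the start of a round, with current bundle $B$ and current independent set $Q'$. By Claim~\ref{claim:thin} and Lemma~\ref{lem:count}(b), there is a plan $(N,K')$ for $x$ with respect to $Q'$ whose lost set has weight at most $3\omega_3(x)$.

Let $R$ be the set of agents of $N$ in layer $d-1$; it is empty if $d=0$. The tokens of $K'\cap O(N)$ lie below layer $d-1$, so they are independent over $Q'\setminus a(N\setminus R)$. By Lemma~\ref{lem:split}, the agents of $R$ have plans with respect to $Q'$ whose lost sets have total weight at most $3\omega_3(x)$. Let $G$ be the set of those $y\in R$ whose lost set has weight at most $2\omega_3(y)$. Then
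\[
\omega_3(R\setminus G)\le\tfrac32\,\omega_3(x).
\]

Let $U$ be the set of tokens $e\in K'\cap O_x$ for which $B+e$ is a bundle. By Lemma~\ref{lem:opt}, equation \eqref{eq:weights} and $t(B)<\rho^{-4}$,
\[
\omega_3(U)\ \ge\ \rho^3(\rho^{-2}-\rho^{-4})\,\omega_3(x)-3\omega_3(x)\ \ge\ 5\omega_3(x)\ >\ \omega_3(R\setminus G).
\]
The set $U$ lies in layer $d-1$, so it is independent over $Q'\setminus a(R)$. By Lemma~\ref{lem:count}(a), some $e\in U$ is not spanned by $Q'\setminus a(G)$.

Hence either $Q'+e$ is independent, or its circuit contains a ticket $a_y$ with $y\in G$. In the second case $y\notin X$, and $Q'+e-a_y$ agrees with $Q'$ below layer $d-1$. So the plan for $y$ is also a plan with respect to $Q'+e-a_y$, and the call for $y$ succeeds by induction. In both cases a new token with the item and tag of $e$ succeeds when tried. Thus no round fails.
\end{proof}

We use the routine through the following consequence, which is stated for the weight $\omega_5$.

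\begin{proposition}
\label{prop:oracle}
Suppose that the instance is feasible. Let $Q$ be independent, and let $P$ be the set of tokens of $Q$ that are not tickets. If $X\cap\bar L\neq\emptyset$ and $\omega_5(X\cap\bar L)\ge\omega_5(P)$, then $\Grow(x,Q)$ with frozen set $X$ succeeds for some $x\in X$.
\end{proposition}
\begin{proof}
Let $R=X\cap\bar L$ and $N=\bar L\setminus X$. Every token of $Q\setminus a(N)$ lies in $P\cup a(R)$ or is the ticket of an agent outside $\bar L$. By Claim~\ref{claim:lift} and Lemma~\ref{lem:count}(b), some $K\subseteq O(\bar L)$ is independent over $Q\setminus a(N)$ and satisfies
\[
\omega_5(O(\bar L)\setminus K)\le\omega_5(P)+\omega_5(R)\le2\omega_5(R).
\]
By Lemma~\ref{lem:split} and averaging, some $x\in R$ has a plan whose lost set has $\omega_5$-weight at most $2\omega_5(x)$. On layer $d$ we have $\omega_3/\omega_5=\rho^{2d}$, and the lost set lies below the layer of $x$. So its $\omega_3$-weight is at most $2\omega_3(x)$, and Lemma~\ref{lem:grow} applies.
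\end{proof}

\subsection{A local search that serves every agent}
\label{sec:local}

Throughout this subsection $\omega=\omega_5$. For each agent $x$ we add to $\bar\M$ a \emph{placeholder} of weight $\rho^{-2}\omega(x)$, as a new summand with one element and rank one. Placeholders lie on no circuit, so their presence in $Q$ has no effect on $\Grow$ or on Proposition~\ref{prop:oracle}.

At all times every agent has a \emph{holding}. This is its ticket, its placeholder, or a bundle of size between $\rho^{-7}$ and $2\rho^{-7}$. Holdings of the last two kinds are \emph{small}. By \eqref{eq:weights},
\begin{equation}
\label{eq:small}
\mbox{a small holding of $x$ has weight at most $2\rho^{-2}\omega(x)$.}
\end{equation}
In addition, some tokens of requests are \emph{reserved}. The set $I$ of all held and reserved tokens is kept independent. To \emph{switch} $x$ to its ticket means to add $a_x$ to $I$ as the new holding of $x$, and then to delete its old holding from $I$.

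For a token $e$ spanned by $I$, let $C(e)$ be the unique minimal subset of $I$ that spans $e$. For a set $W$ of such tokens, let $C(W)=\bigcup_{e\in W}C(e)$. For $Y\subseteq I$, let $\sigma(Y)$ be the weight of those tokens of $Y$ that belong to small holdings. We call $Y$ \emph{admissible} if $\sigma(Y)>0$, every reserved token lies in $Y$, and the reserved tokens have total weight at most $\sigma(Y)$. The following procedure removes a token of an admissible set from $I$.

\medskip\noindent
{\bf Procedure} $\Release(Y)$.
\begin{enumerate}
\item Let $A$ be the set of agents that have a small holding meeting $Y$. If $I+a_x$ is independent for some $x\in A$, switch $x$ to its ticket and return.
\item Fix $\sigma_0=\sigma(Y)$, $Y_1=Y\cup C(a(A))$ and $X=A\cup\{x:a_x\in Y_1\}$. The call keeps its own list of \emph{open} requests, initially empty. At any moment $W$ denotes the set of all tokens in these requests, and
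\[
Q=Y_1\cup W\cup\{a_y\in I:\ y\mbox{ has no open request in this call}\}.
\]
\item While $Y_1\subseteq I$, apply the first of the following rules that is applicable.
\begin{enumerate}
\item[(a)] If $\sigma(Y_1)\ge\rho\sigma_0$, call $\Release(Y_1)$.
\item[(b)] If an open request $(y,B)$ has a token $e\notin I$ with $I+e$ independent, reserve $e$. If the reserved part of $B$ now has size at least $\rho^{-7}$, make it the holding of $y$, delete the old holding of $y$ from $I$, and close the request.
\item[(c)] If $\omega(W)<2\rho\sigma_0$, find $x\in X$ for which $\Grow(x,Q)$ with frozen set $X$ succeeds, and open all the requests it returns. If there is no such $x$, stop the whole algorithm and report infeasibility.
\item[(d)] Call $\Release(Y_1\cup C(W))$.
\end{enumerate}
\item Delete from $I$ the tokens still reserved by this call. If $Y\subseteq I$, choose $x\in A$ with $I+a_x$ independent and switch it to its ticket. Return.
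\end{enumerate}

\begin{lemma}
\label{lem:release}
Let $Y$ be admissible. Then $\Release(Y)$ is well defined, and it reports infeasibility only if the instance is infeasible. Its loop has $O(m^2+1)$ iterations, and each recursive call is on an admissible set $Y'$ with $\sigma(Y')\ge\rho\,\sigma(Y)$. If the call returns, then:
\begin{enumerate}
\item[(R1)] the tokens reserved before the call stay reserved throughout, and they are the only reserved tokens at the end;
\item[(R2)] some token of $Y$ leaves $I$ during the call, and no token enters $I$ after the first time this happens.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:small}, $\sigma$ is bounded by the total weight of the agents. We may therefore assume the lemma for admissible sets $Y'$ with $\sigma(Y')\ge\rho\sigma_0$. We verify the first four points below together, by induction over the iterations of the loop.

\medskip\noindent
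\emph{Nothing enters $I$ in the loop after a token of $Y_1$ has left.}
Rule (b) inserts before it deletes. Every recursive call is on a superset of $Y_1$ and satisfies (R2). So after the first departure from $Y_1$ there are only deletions until the next test of the loop, and that test fails. In particular, at the start of each iteration the holdings that meet $Y_1$ are the same as in Step~2. They include the holdings of all agents of $X$.

\medskip\noindent
\emph{The set $Q$ is independent at the start of each iteration.}
Initially $Q\subseteq I$. Rule (a) ends the loop. Under rule (b) the set $Q$ can only shrink, since an agent whose request has just been closed does not hold its ticket. After rule (c) the new $Q$ is contained in the set in \eqref{eq:output}, because the tickets in $Y_1$ are frozen. During rule (d), $Q$ grows only when a ticket enters $I$. By (R2), just before that moment $I$ contains $Y_1\cup C(W)$ and hence spans $Q$. The entering ticket is not spanned by $I$, so $Q$ stays independent.

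\medskip\noindent
\emph{Rule (c) succeeds on feasible instances.}
When rule (c) is reached we have $\sigma(Y_1)<\rho\sigma_0$. By admissibility, the tokens of $Y_1$ that are not tickets then have weight at most $(\rho+1)\sigma_0$. So the set $P$ of tokens of $Q$ that are not tickets has $\omega(P)\le(3\rho+1)\sigma_0$.

The set $a(X\setminus\bar L)$ is independent by Claim~\ref{claim:lift} and is spanned by $Y_1$. Hence $\omega(X\setminus\bar L)\le\omega(Y_1)$ by Lemma~\ref{lem:count}(a). The set $X$ is the disjoint union of $A$ and the owners of the tickets in $Y_1$, and $\omega(A)\ge\rho^2\sigma_0/2$ by \eqref{eq:small}. Therefore
\[
\omega(X\cap\bar L)\ \ge\ \omega(X)-\omega(Y_1)\ \ge\ \bigl(\rho^2/2-\rho-1\bigr)\sigma_0\ \ge\ (3\rho+1)\sigma_0,
\]
where the last step uses $\rho\ge9$. This is positive and at least $\omega(P)$, so Proposition~\ref{prop:oracle} applies.

\medskip\noindent
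\emph{Recursive calls are on admissible sets with $\sigma\ge\rho\sigma_0$.}
Rule (a) can apply only in the first iteration, and there the claim is immediate. In rule (d) the set $I$ spans $W$, since rule (b) does not apply. So $Y'=Y_1\cup C(W)$ is defined, and it contains all reserved tokens.

An open request $(y,B)$ has $\omega(B)\ge\rho\,\omega(y)$ by \eqref{eq:weights}, and its reserved part has weight at most $\rho^{-3}\omega(B)$. Thus the agents with open requests have weight at most $\omega(W)/\rho$, and the tokens reserved by this call have weight at most $\rho^{-3}\omega(W)$.

Let $Z$ consist of $Y_1$ and of the tickets in $Y'$ whose owners have no open request. The sets $Z$ and $W$ are disjoint subsets of $Q$, so $W$ is independent over $Z$. As $Y'$ spans $W$, Lemma~\ref{lem:count}(a) gives $\omega(W)\le\omega(Y'\setminus Z)$. Every token of $Y'\setminus Z$ belongs to a small holding, or is reserved by this call, or is the ticket of an agent with an open request. Hence
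\[
\sigma(Y')\ \ge\ (1-\rho^{-1}-\rho^{-3})\,\omega(W)\ \ge\ \omega(W)/2\ \ge\ \rho\sigma_0,
\]
where the last step holds because rule (c) does not apply. The total reserved weight is at most $\sigma_0+\rho^{-3}\omega(W)\le\omega(W)/2\le\sigma(Y')$. So $Y'$ is admissible.

\medskip\noindent
\emph{The loop is short.}
Each use of rule (c) opens a request for an agent of $X$. Closing such a request deletes a holding that meets $Y_1$, and so ends the loop. Since $W$ is independent, rule (c) succeeds at most $m$ times. Each use creates at most $m$ tokens, and each token is reserved at most once. So rule (b) is used at most $m^2$ times.

Suppose that rule (d) returns and the loop continues. Let $I^-$ be the set $I$ just before the first departure from $Y'$, and let $z\in Y'$ be a token that departs at that moment. Then $z\notin Y_1$, and $z$ is not reserved by (R1). So $z\in C(e)$ for some unreserved $e\in W$. By (R2) we now have $I\subseteq I^--z$. The unique circuit of $I^-+e$ contains $z$, so $I+e$ is independent. The next iteration therefore uses rule (b). It follows that rule (d) is used at most $m^2+1$ times.

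\medskip\noindent
\emph{The last step.}
The call deletes only holdings and its own reserved tokens, and Step~4 deletes all of the latter. This gives (R1). If a token of $Y$ has left $I$ in the loop, then (R2) holds by the first point. Otherwise the first token to leave $Y_1$ lay in $C(a_x)$ for some $x\in A$, and nothing has entered $I$ since. As in the previous paragraph, $I+a_x$ is independent. So the switch in Step~4 is possible. It inserts a ticket and then deletes a holding that meets $Y$, which gives (R2). The same is true of a switch in Step~1.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:layered}]
Start with every agent holding its placeholder. While $I$ contains a placeholder $z$, call $\Release(\{z\})$. By (R1) nothing is reserved between these calls, so $\{z\}$ is admissible. By (R2) the call removes $z$, and placeholders never return to $I$. Unless infeasibility is reported, the final holdings form a $\rho^{-7}$-solution.

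Along a chain of recursive calls, $\sigma$ starts at $\rho^{-2}$ or more and grows by a factor of at least $\rho$ at each step. It never exceeds the total weight of the agents, which is at most $k(h+1)^2\rho^{7h}\le\rho^{9h}$. So the recursion has depth $O(h)$. Each call makes polynomially many calls to $\Release$ and to $\Grow$. The total time is $n^{O(h)}$.
\end{proof}

\subsection{A constant factor approximation}
\label{sec:final}

It remains to combine Proposition~\ref{prop:layered} with two runs of the auction.

\begin{repdemands}
Let $\F$ be a matroid, let $b_1,\ldots,b_k>0$, and let $\rho\ge9$ be an integer. In deterministic time $n^{O(1+\log n/\log\rho)}$ one can either find sets with $S_1\uplus\cdots\uplus S_k\in\F$ and $f_i(S_i)\ge\rho^{-13}b_i$ for all $i$, or correctly report that no feasible allocation has $f_i(S_i)\ge b_i$ for all $i$.
\end{repdemands}
\begin{proof}
{\sc Step 1.} Run the algorithm of Proposition~\ref{prop:layered}. We may assume that it returns a $\rho^{-7}$-solution of the lifted instance.

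\medskip
{\sc Step 2.} We remove the index $d$. Let $\N$ be the direct sum of copies of $\M$ indexed by $\ell\in\{-h-2,\ldots,h\}$, with $\kappa=\rho^\ell$ on copy $\ell$. We identify each layer of $\bar\M$ with $\N$. Let $\A=[k]\times\{0,\ldots,h\}$, where the ticket of $(i,\ell)$ is $a_i$ in copy $\ell$. Take $p=8$ and $H=3h$.

The offer to $(i,\ell)$ at level $u$ is what the agent $(i,\ell,\lfloor u/3\rfloor)$ received in Step~1. If that is a bundle, we use fresh duplicates of its tokens and give them level $u-3$. Its size is at least $\rho^{-7}=\rho^{1-p}$.

The set $J_u$ is a duplicate of a subset of layer $\lfloor u/3\rfloor$ of the lifted solution, so (A1) holds. A token $e$ with tag $\rho^{-s}$ in the offer to $(i,\ell)$ at level $u$ satisfies
\[
\kappa(e)\rho^{u(e)}=\rho^{\ell+11-s}\rho^{u-3}=\rho^{8}\,t(e)\,\rho^{\ell}\rho^{u},
\]
which is (A2). Every ticket has weight at least $1$, and $\kappa(a(\A))\le2k\rho^h\le\rho^{3h}$, so (A3) holds. Lemma~\ref{lem:auction} gives each $(i,\ell)$ its ticket or a bundle of size at least $\rho^{-10}$, and all these tokens are independent in $\N$. A token of $(i,\ell)$ with tag $\rho^{-s}$ still lies in copy $\ell+11-s$.

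\medskip
{\sc Step 3.} We remove the index $\ell$. Apply Lemma~\ref{lem:auction} to the matroid $\M$, with $\kappa=1$, $\A=[k]$, $p=11$ and $H=h$. The offer to $i$ at level $\ell$ is what $(i,\ell)$ received in Step~2, and the level of a tagged token is the index of its copy. The bundles have size at least $\rho^{-10}=\rho^{1-p}$. Condition (A1) is the independence of each copy, (A2) is the identity $\rho^{\ell+11-s}=\rho^{11}\rho^{-s}\rho^\ell$, and (A3) is $\rho^h\ge k$.

We obtain a $\rho^{-13}$-solution of the original instance, and hence the required allocation. The running time is dominated by Step~1, which takes $n^{O(h)}$.
\end{proof}

\begin{repmain}
There is an absolute constant $C$ and a deterministic $C$-approximation for MMSA($\F$), for every matroid $\F$, that runs in time $n^{O(\log n)}$.
\end{repmain}
\begin{proof}
If $\OPT=0$, every feasible allocation is optimal. Otherwise let $i$ be a worst-off agent in an optimal allocation, and let $v$ be the item of its set with the largest value $f_i(\{v\})$. Then $f_i(\{v\})\le\OPT\le nf_i(\{v\})$. So one of the numbers $b=2^jf_i(\{v\})$, where $i\in[k]$, $v\in V$ and $0\le j\le\log_2n$, satisfies $b\le\OPT<2b$.

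For each positive $b$ of this form, apply Theorem~\ref{thm:demands} with $\rho=9$ and $b_1=\cdots=b_k=b$. Return the best allocation found, or the empty allocation if there is none. Its value is at least $\OPT/(2\cdot9^{13})$.
\end{proof}

The same argument with $\rho=\lfloor(\alpha/2)^{1/13}\rfloor$ gives an $\alpha$-approximation in time $n^{O(1+\log n/\log\alpha)}$ for every $\alpha\ge2\cdot9^{13}$.

\section{Conclusions}

We have shown that max-min allocation with monotone submodular utilities and a matroid constraint has a constant factor approximation in quasi-polynomial time. This includes the Santa Claus problem with unrelated additive utilities.

The main question left open is whether a constant factor is possible in polynomial time. The lifting and both auctions already run in polynomial time. Only the two recursions of Section~\ref{sec:layered}, each of logarithmic depth, do not. A polynomial time version of Proposition~\ref{prop:layered} would therefore suffice. It also remains open how close the constant can be brought to the hardness bound of $2$.

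\appendix

\section{Properties of matroids}
\label{sec:matroids}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Each statement can be checked separately in every summand, so we may assume that all weights are $1$. If $K$ is independent over $Z$, then
\[
r(Z\cup P\cup K)-r(Z\cup P)\ \ge\ (r(Z)+|K|)-(r(Z)+|P|)\ =\ |K|-|P| .
\]
In (a) the left side is zero. In (b) it equals $|K'|$ for a maximal subset $K'\subseteq K$ that is independent over $Z\cup P$. In (c) the number of tokens spanned by their predecessors is $|Z|-r(Z)$, and $r(Z)\ge|Z\cap J|$.
\end{proof}

For Lemma~\ref{lem:exchange} we use the matroid partition theorem \cite{Schrijver03}. Given two matroids on $T$ with rank functions $r_1$ and $r_2$, it states that $T$ can be partitioned into an independent set of the first and an independent set of the second if and only if $r_1(S)+r_2(S)\ge|S|$ for all $S\subseteq T$.

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
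We use induction on $q$; the case $q=0$ is trivial. Let $r$ be the rank function after contracting $Z$, and put $K'=K_2\cup\cdots\cup K_q$. For $S\subseteq T$, submodularity gives
\[
r(S\cup K_1)+r(S\cup K')\ \ge\ r(S)+r(K_1\cup K')\ =\ |S|+|K_1|+|K'| .
\]
Apply the partition theorem to the two matroids obtained by further contracting $K_1$ and $K'$, respectively. It gives a set $T_1\subseteq T$ such that $Z\cup(T\setminus T_1)\cup K_1$ and $Z\cup T_1\cup K'$ are both independent. The induction hypothesis for $Z\cup T_1$, $T\setminus T_1$ and $K_2,\ldots,K_q$ now supplies $T_2,\ldots,T_q$.
\end{proof}

\end{document}
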